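\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cS}{\mathcal S}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\DK}{\operatorname{DK}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[The integral Hodge conjecture for generalized Prym varieties]{On the integral Hodge conjecture for generalized Prym varieties}
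\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\wt C\to C$ be a very general Galois cover of curves with group $G$, where $C$ has large genus. Every $G$-lattice $\Lambda$ defines a generalized Prym variety $P(\Lambda)$. We prove that a homomorphism between two such abelian varieties factors through a product of Jacobians if and only if it comes from a map of lattices that factors through a permutation lattice. In particular, the integral Hodge conjecture holds for curve classes on $\widehat{P(\Lambda)}\times P(\Lambda)$ exactly when $\Lambda$ is a direct summand of a permutation lattice. The proof rests on an integral obstruction that applies to arbitrary unipotent degenerations of abelian varieties.
\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are complex. For an abelian variety $X$, let $m(X)$ be the least positive integer $m$ such that multiplication by $m$ on $X$ factors through a product of Jacobians of curves. This is the order, modulo algebraic classes, of the Hodge class in $H_2(\widehat X\times X,\Z)$ given by the identity of $X$. By work of Beckmann--de Gaay Fortman \cite{BdGF} and Voisin \cite[Theorem 1.4]{Voisin}, the integral Hodge conjecture holds for curve classes on $\widehat X\times X$ if and only if $m(X)=1$. If $X$ has dimension $g$ and a principal polarization $\Theta$, then $m(X)$ divides every integer $m$ for which $m\cdot\theta_{g-1}$ is algebraic, where $\theta_{g-1}=[\Theta]^{g-1}/(g-1)!$.

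Engel, de Gaay Fortman and Schreieder \cite{EGFS} discovered that $\theta_{g-1}$ need not be algebraic. Engel and Schreieder \cite{ES} then proved that, for very general $(X,\Theta)$, every such $m$ is divisible by all primes up to $g/2$. The obstruction in these papers tests divisibility by a prime but not by its powers. It yields the exact answer when the known upper bound is $2$ or $6$, see \cite{EGFS,EGFS-A6}.

Here we compute $m(X)$ exactly for very general generalized Prym varieties over curves of large genus, with an arbitrary Galois group and an arbitrary lattice.

Let $G$ be a finite group. A \emph{$G$-lattice} is a finitely generated free $\Z$-module with an action of $G$. It is a \emph{permutation lattice} if $G$ permutes some basis. A \emph{$G$-cover} is a possibly ramified Galois cover $\wt C\to C$ of connected smooth projective curves with group $G$. Let $j\colon C^\circ\hookrightarrow C$ be the complement of the branch locus. A $G$-lattice $\Lambda$ defines a local system on $C^\circ$, and
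$$
H(\Lambda)\coloneqq H^1(C,j_\ast\Lambda)/\mathrm{torsion}\ \subset\ \bigl(H^1(\wt C,\Q)\otimes\Lambda\bigr)^G
$$
is a polarizable Hodge structure of weight one. The \emph{generalized Prym variety} $P(\Lambda)$ is the abelian variety with first homology $H(\Lambda)(1)$, cf.\ \cite{Kanev,Donagi}. The functor $P$ is additive, and $P(\Z[G/G'])$ is the Jacobian of $\wt C/G'$ for every subgroup $G'$. So $P$ takes permutation lattices to products of Jacobians. Our main theorem says that, for a very general cover, no other Jacobians produce additional factorizations.

\begin{theorem}\label{thm:main}
Let $G$ be a finite group and let $r\geq1$. Let $\wt C\to C$ be a very general member of any connected component of the Hurwitz space of $G$-covers of curves of genus $h\geq20r^2|G|^9$. Let $\Lambda'$ and $\Lambda$ be $G$-lattices with $\rk\Lambda\leq r$.
\begin{enumerate}
\item\label{item:main:1} Every homomorphism $P(\Lambda')\to P(\Lambda)$ equals $P(\varphi)$ for a unique $\varphi\in\Hom_G(\Lambda',\Lambda)$.
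\item\label{item:main:2} The homomorphism $P(\varphi)$ factors through a product of Jacobians if and only if $\varphi$ factors through a permutation lattice.
\end{enumerate}
\end{theorem}

The substance of the theorem is the ``only if'' part of \eqref{item:main:2}. Let $m(\Lambda)$ be the least positive integer $m$ such that multiplication by $m$ on $\Lambda$ factors through a permutation lattice. The lattices with $m(\Lambda)=1$ are the \emph{invertible} lattices from the theory of algebraic tori, see \cite{CTS}.

\begin{corollary}\label{cor:IHC}
In the situation of Theorem \ref{thm:main}, we have
$$
m(P(\Lambda))=m(\Lambda).
$$
In particular, the integral Hodge conjecture holds for curve classes on $\widehat{P(\Lambda)}\times P(\Lambda)$ if and only if $\Lambda$ is invertible.
\end{corollary}

An element $\lambda\in\Lambda$ with stabilizer $G_\lambda$ defines a map $\Z[G/G_\lambda]\to\Lambda$, and hence an \emph{Abel--Prym curve} $\wt C/G_\lambda\to P(\Lambda)$. Up to a factor of two, these curves account for all algebraic curve classes.

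\begin{corollary}\label{cor:Abel-Prym}
In the situation of Theorem \ref{thm:main}, assume that the cover is \'etale. Then for every curve $Z\subset P(\Lambda)$, the class $2[Z]$ is an integral linear combination of classes of Abel--Prym curves.
\end{corollary}

We single out two examples. The first shows that every positive integer is of the form $m(X)$.

\begin{corollary}\label{cor:degree-d}
Let $C'\to C$ be a very general connected cover of degree $d$ that is \'etale, or simply branched with $d\geq3$. If the genus of $C$ is large in terms of $d$, then the Prym variety $X=\ker(JC'\to JC)^0$ satisfies $m(X)=d$.
\end{corollary}

Lange and Pauly \cite{LP} showed that \'etale covers with Galois group the Weyl group $W(E_8)$ give rise to Prym--Tyurin varieties of exponent $60$. This exponent cannot be lowered, even if one allows non-effective cycles. The corresponding statement for exponent $6$ and abelian sixfolds is the main result of \cite{EGFS-A6}.

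\begin{corollary}\label{cor:E8}
Let $X=P(E_8)$ be the principally polarized abelian variety of dimension $g=8(h-1)$ attached to a very general \'etale $W(E_8)$-cover of a curve of large genus $h$. Then $m\cdot\theta_{g-1}$ is algebraic if and only if $60\mid m$.
\end{corollary}

Some hypothesis on the genus is necessary: the sign lattice of $\Z/2$ is not invertible, whereas general Prym varieties of \'etale double covers are Jacobians in dimension at most three. We have not tried to optimize our bound. We do not know whether the factor $2$ in Corollary \ref{cor:Abel-Prym} is needed. Our results do not determine the least algebraic multiple of $\theta_{g-1}$ on a very general principally polarized abelian variety, but see Remark \ref{rem:Ag}.

Following \cite{EGFS}, we study degenerations over a base of high dimension. Let $B$ be a smooth affine variety with regular functions $(t_s)_{s\in S}$ that form local coordinates at a point $0\in B$, and put $B^\star=\{\prod t_s\neq0\}$. Let $X\to B^\star$ be an abelian scheme whose monodromy near $0$ is unipotent. Write $H$ for the first homology of a fiber near $0$, and $1+N_s$ for the monodromy about $\{t_s=0\}$. For $I\subset S$, put
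\begin{equation}\label{eq:U}
U_I\coloneqq H\Big/\bigcap_{s\in I}\ker N_s .
\end{equation}
Let $\cS$ be the set of subsets of $S$. A \emph{sheaf on $\cS$} is a system of abelian groups $F_I$ with transitive maps $F_I\to F_{I'}$ for $I'\subset I$. We write $D^b(\cS)$ for the bounded derived category of such sheaves. The groups $U_I$ form a sheaf $U$, and their bar complexes form an object $\Z[BU]$ of $D^b(\cS)$. Sending a $1$-simplex $[u]$ to $u$ defines a morphism
$$
\epsilon\colon\Z[BU]\longrightarrow U[1].
$$
It has a section at each single $I$, but in general not in $D^b(\cS)$. Our main geometric tool is the following.

\begin{theorem}\label{thm:lift}
Let $\phi\colon X'\to X$ be a homomorphism of abelian schemes over $B^\star$, both with unipotent monodromy near $0$. Let $U'$ and $U$ be the associated sheaves on $\cS$. If $\phi$ factors through a product of Jacobians on a very general fiber, then there is a morphism $\Phi\colon U'[1]\to\Z[BU]$ in $D^b(\cS)$ with $\epsilon\circ\Phi=\phi$.
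\end{theorem}

This plays the role of the reduction to regular matroids in \cite{EGFS}, which we do not use. It has integral coefficients and allows monodromy operators of any rank. As in \cite{EGFS}, the main difficulty is that the curves exist only after an uncontrolled base change. We overcome this with Artin's vanishing theorem.

To deduce Theorem \ref{thm:main}, we apply Theorem \ref{thm:lift} to a degeneration of $C$ whose dual graph contains large complete graphs. From $\Phi$ we extract a $G$-equivariant lifting of $\varphi$ to a truncation of the group ring $\Z[\Lambda]$. The permutation lattices that we are looking for are then the group rings $\Z[\Lambda/q\Lambda]$. The extraction is a truncated form of the Eilenberg--Moore construction. The use of truncated group rings is dual to the use of polynomial test functions in \cite{ES}. For a single lattice with a group action, obstructions to splitting its bar complex go back to Charlap and Vasquez \cite{CV}.

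\section{Liftings to the bar complex via alterations}

In this section we prove Theorem \ref{thm:lift}. Put $n=|S|=\dim B$. After rescaling the $t_s$, they identify a neighborhood of $0$ with the unit polydisc $\Delta^S$. We give $\cS$ the topology whose open sets are those closed under passing to subsets. Sheaves on this space are the same as sheaves on $\cS$ in the sense of the introduction.

\subsection{A retraction}
Let $\pi\colon B'\to B$ be a proper, surjective, generically finite morphism from a smooth variety. Poincar\'e duality provides a trace map $\tr\colon R\pi_\ast\Z\to\Z$. The next lemma is a geometric form of the surjectivity of corestriction in top cohomological degree.

\begin{lemma}\label{lem:trace}
The map $\tr\colon H^n(\pi^{-1}(B^\star),\Z)\to H^n(B^\star,\Z)$ is surjective.
\end{lemma}

\begin{proof}
By Artin's theorem, a constructible sheaf on an affine variety of dimension $d$ has no cohomology in degrees above $d$, see \cite[Theorem 3.1.13]{Lazarsfeld}. Consider the map of constructible sheaves $\pi_\ast\Z\to\Z$ on the affine variety $B^\star$ that is induced by $\tr$. It is surjective over the dense open set on which $\pi$ is finite \'etale. So its cokernel is supported in dimension less than $n$ and has no $H^n$. Its kernel has no $H^{n+1}$. It follows that $H^n(B^\star,\pi_\ast\Z)\to H^n(B^\star,\Z)$ is surjective. This map factors through the one in the lemma.
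\end{proof}

Put $Y=\pi^{-1}(\Delta^S)$ and $Q=[0,1)^S$, and consider the continuous maps
$$
\rho\colon Y\to Q,\quad y\mapsto(|t_s(\pi(y))|)_{s\in S},\qquad\qquad
\kappa\colon Q\to\cS,\quad x\mapsto\{s\mid x_s=0\}.
$$
The map $\rho$ is proper. Let $f=\kappa\circ\rho$.

\begin{lemma}\label{lem:orthant}
For $F\in D^b(\cS)$, the map $F\to R\kappa_\ast\kappa^\ast F$ is an isomorphism.
\end{lemma}

\begin{proof}
The category $D^b(\cS)$ is generated by the constant sheaves on the closed sets $\{I\mid I\supset I_0\}$, as one sees by descending induction on $I_0$. Let $F$ be such a sheaf, with value $M$. The stalk of $R\kappa_\ast\kappa^\ast F$ at $I$ is the cohomology with coefficients in $M$ of
$$
\{x\in Q\mid x_s=0\text{ for }s\in I_0,\ x_s>0\text{ for }s\notin I\}.
$$
This set is convex, and it is nonempty exactly when $I\supset I_0$.
\end{proof}

\begin{proposition}\label{prop:retraction}
For $F\in D^b(\cS)$, the map $F\to Rf_\ast f^\ast F$ has a left inverse that is natural in $F$.
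\end{proposition}

\begin{proof}
Since $\rho$ is proper, the projection formula gives $R\rho_\ast f^\ast F=\kappa^\ast F\otimes^LR\rho_\ast\Z$. By Lemma \ref{lem:orthant}, it is therefore enough to find a left inverse of $\Z_Q\to R\rho_\ast\Z$. Let $\iota\colon Q^\star=(0,1)^S\hookrightarrow Q$. We have $\Z_Q=R\iota_\ast\Z$, so by adjunction it is enough to find a left inverse over $Q^\star$.

Let $\eta\in H^n(B^\star,\Z)$ be the product of the classes $dt_s/(2\pi i t_s)$. By Lemma \ref{lem:trace}, $\eta=\tr(\omega)$ for some class $\omega$. Over $(\Delta^\star)^S$, consider the composition
$$
R\pi_\ast\Z\xrightarrow{\ \cup\,\omega\ }R\pi_\ast\Z[n]\xrightarrow{\ \tr\ }\Z[n].
$$
Its composition with $\Z\to R\pi_\ast\Z$ is $\eta$. Push it forward along $(\Delta^\star)^S\to Q^\star$ and integrate over the fibers $(S^1)^S$. We obtain a morphism $R\rho_\ast\Z\to\Z$ on $Q^\star$ that sends $1$ to $\int_{(S^1)^S}\eta=1$.
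\end{proof}

\subsection{Proof of Theorem \ref{thm:lift}}
The hypothesis implies that $\phi$ factors through a product of Jacobians over a finite extension of the function field of $B$. By stable reduction after alteration \cite{deJong} and resolution of singularities, we find
\begin{itemize}
\item a morphism $\pi\colon B'\to B$ as above, with a simple normal crossing divisor $\Sigma\supset\pi^{-1}(B\setminus B^\star)$;
\item finitely many families $\mathcal Z_i\to B'$ of stable one-pointed curves that are smooth over $B'\setminus\Sigma$;
\item homomorphisms $a_i\colon X'\to J\mathcal Z_i$ and $b_i\colon J\mathcal Z_i\to X$ over $B'\setminus\Sigma$ with $\phi=\sum b_i\circ a_i$.
\end{itemize}
\smallskip

\textbf{Step 1.} We attach sheaves on $Y$ to these abelian schemes.

Let $W$ be one of $X'$, $X$ and $J\mathcal Z_i$. For $y\in Y$, let $O_y$ be a small polydisc around $y$ and let $H_y$ be the first homology of a fiber of $W$ over $O_y\setminus\Sigma$. The local monodromy is unipotent. Recall that the logarithms $N$ of its standard generators have pairwise products zero, including their squares. Recall also that the symmetric forms $\langle Nx,x'\rangle$ defined by a polarization are semidefinite, all of the same sign, see \cite[Expos\'e IX]{SGA7}. Let $\mathcal U(W)_y$ be the quotient of $H_y$ by its local monodromy invariants. The local monodromy acts trivially on this group, so it does not depend on the choice of fiber. For $y'\in O_y$ there is a canonical surjection $\mathcal U(W)_y\to\mathcal U(W)_{y'}$. These maps are transitive, and so they define a sheaf $\mathcal U(W)$ on $Y$ that is functorial in $W$.

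For $W=X$, the logarithm of the monodromy about a component of $\Sigma$ is $\sum\nu_sN_s$, where $\nu_s\geq0$ is the order of $t_s$ along that component. By semidefiniteness, its kernel is $\bigcap_{\nu_s>0}\ker N_s$. Moreover, $s\in f(y)$ if and only if $\nu_s>0$ for some component through $y$. Hence $\mathcal U(X)=f^\ast U$, and likewise $\mathcal U(X')=f^\ast U'$.

Let $\Gamma_{i,y}$ be the dual graph of the fiber of $\mathcal Z_i$ at $y$, with the base vertex given by the marked point. By the Picard--Lefschetz formula, the local invariants for $J\mathcal Z_i$ are the classes orthogonal to all vanishing cycles. Thus $\mathcal U(J\mathcal Z_i)_y=H_1(\Gamma_{i,y},\Z)$. For $y'\in O_y$, the transition map is induced by the canonical edge contraction $\Gamma_{i,y}\to\Gamma_{i,y'}$. The same contractions define a sheaf of groups $\mathcal F_i$ on $Y$ with stalks $\pi_1(\Gamma_{i,y})$, whose abelianization is $\mathcal U(J\mathcal Z_i)$.
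\smallskip

\textbf{Step 2.} We construct a lifting on $Y$.

Let $\Z[B\mathcal F_i]_{>0}$ be the part of the bar complex of $\mathcal F_i$ in positive homological degrees. The stalks of $\mathcal F_i$ are free groups, so the natural map $\Z[B\mathcal F_i]_{>0}\to\mathcal U(J\mathcal Z_i)[1]$ is a quasi-isomorphism. Let $\Psi$ be the sum over $i$ of the morphisms
$$
f^\ast U'[1]\xrightarrow{\ a_i\ }\mathcal U(J\mathcal Z_i)[1]\xleftarrow{\ \sim\ }\Z[B\mathcal F_i]_{>0}\xrightarrow{\ b_i\ }f^\ast\Z[BU]
$$
in the derived category of $Y$. Then $\epsilon\circ\Psi=\sum b_i\circ a_i=f^\ast\phi$.
\smallskip

\textbf{Step 3.} We descend the lifting to $\cS$.

Define $\Phi$ as the composition
$$
U'[1]\longrightarrow Rf_\ast f^\ast U'[1]\xrightarrow{\ Rf_\ast\Psi\ }Rf_\ast f^\ast\Z[BU]\longrightarrow\Z[BU],
$$
where the last arrow is the left inverse from Proposition \ref{prop:retraction}. This left inverse is natural with respect to $\epsilon$ and $\phi$, so $\epsilon\circ\Phi=\phi$. \qed

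\section{Construction of equivariant liftings}

For a finitely generated free abelian group $L$ and an integer $k\geq1$, put
$$
\Z[L]_{\leq k}\coloneqq\Z[L]/\mathfrak a^{k+1},
$$
where $\mathfrak a$ is the augmentation ideal. This group has a natural filtration with graded pieces $\operatorname{Sym}^iL$ for $0\leq i\leq k$. We again write $\epsilon\colon\Z[L]_{\leq k}\to L$ for the map $[x]\mapsto x$.

\subsection{A labelled graph}\label{subsec:graph}
Fix $k\geq1$ and a set $V=V_1\sqcup V_2$ with $|V_1|=|V_2|=2k+1$. Let $\Gamma$ be the oriented graph with vertex set $V\sqcup\{\ast\}$ and with the following edges $e$, each carrying a label $\gamma_e\in G$:
\begin{itemize}
\item one edge with label $1$ between any two vertices of $V_1$, and between any two vertices of $V_2$;
\item an edge from $v$ to $w$ with label $\gamma$, for each $(v,w,\gamma)\in V_1\times V_2\times G$;
\item an edge from $v$ to $\ast$ with label $1$, for each $v\in V$.
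\end{itemize}
Let $E$ be the set of edges, and let $S$ be any finite set containing $E$. For a $G$-lattice $\Lambda$, consider the complex
$$
A=\bigl[\Lambda^E\xrightarrow{\ \partial\ }\Lambda^V\bigr],\qquad \partial(\lambda e)=(\gamma_e\lambda)w-\lambda v\quad\text{for }e\colon v\to w,
$$
in homological degrees $1$ and $0$. The first term of $\partial(\lambda e)$ is omitted if $w=\ast$.

\begin{definition}
A subgroup $U\subset\ker\partial$ is \emph{full} if it contains every element of $\ker\partial$ that is supported on a triangle with vertices in $V$. We also write $U$ for the sheaf on $\cS$ whose value $U_I$ is the image of $U$ in $\Lambda^{I\cap E}$.
\end{definition}

\begin{theorem}\label{thm:equivariant}
Let $\varphi\colon\Lambda'\to\Lambda$ be a map of $G$-lattices. Let $U'\subset(\Lambda')^E$ and $U\subset\Lambda^E$ be full subgroups with $\varphi(U')\subset U$. Assume that there is a morphism $\Phi\colon U'[1]\to\Z[BU]$ in $D^b(\cS)$ with $\epsilon\circ\Phi=\varphi$. Then there is a $G$-equivariant homomorphism $\sigma\colon\Lambda'\to\Z[\Lambda]_{\leq k}$ with $\epsilon\circ\sigma=\varphi$.
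\end{theorem}

\subsection{Proof of Theorem \ref{thm:equivariant}}
A \emph{framed clique} $(K,\tau)$ is a complete simple subgraph $K\subset\Gamma$ with at least $2k+1$ vertices, all in $V$, together with elements $\tau_v\in G$ such that $\tau_v=\tau_w\gamma_e$ for each edge $e\colon v\to w$ of $K$. We will attach a lifting of $\varphi$ to each framed clique and then compare these liftings.

Fix $(K,\tau)$. For a set $J$ of vertices of $K$, let $E(J)$ be the set of edges of $K$ with both ends in $J$. A complex $F$ of sheaves on $\cS$ gives a covariant functor $J\mapsto F(J)\coloneqq F_{S\setminus E(J)}$. For any covariant functor $F$ from such sets $J$ to complexes, let $\check C(F)$ be the total complex of the alternating \v Cech complex
$$
\bigoplus_{|J|=1}F(J)\xrightarrow{\ \delta\ }\bigoplus_{|J|=2}F(J)\xrightarrow{\ \delta\ }\cdots,
$$
with differential $\delta+(-1)^{|J|-1}\partial$. The first term has \v Cech degree zero. Let $\check H(F)$ be the homology of $\check C(F)$ in total degree zero. This construction preserves quasi-isomorphisms, so $\Phi$ induces a map
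$$
\Phi_\ast\colon\check H(U'[1])\longrightarrow\check H(\Z[BU]).
$$

Let $A(J)$ be the quotient of $A\oplus\Lambda$, with $\Lambda$ in degree zero, by the elements
$$
\lambda e\quad(e\in E(J))\qquad\text{and}\qquad(\lambda v,-\tau_v\lambda)\quad(v\in J),\qquad\lambda\in\Lambda .
$$
They span a subcomplex because $\tau_v=\tau_w\gamma_e$. Thus
$$
A(J)=\bigl[\Lambda^{E\setminus E(J)}\longrightarrow\Lambda^{V\setminus J}\oplus\Lambda\bigr]\qquad\text{and}\qquad A(\emptyset)=A\oplus\Lambda .
$$
For $J\neq\emptyset$, this is the complex obtained by contracting $J$ to one vertex, and the last summand is the coefficient of that vertex. Since $U\subset\ker\partial$, we have natural maps of complexes $U(J)[1]\to A(J)$.

For a complex $M=[M_1\to M_0]$, let $\DK(M)$ be the simplicial abelian group given by the Dold--Kan correspondence. It has $\DK(M)_n=M_0\oplus M_1^n$, and $\DK(U[1])=BU$. We identify simplicial abelian groups with their chain complexes.

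\begin{lemma}\label{lem:Cech}
The natural maps
$$
A(\emptyset)\longrightarrow\check C(A(-))\qquad\text{and}\qquad\Z[\DK A(\emptyset)]_{\leq k}\longrightarrow\check C\bigl(\Z[\DK A(-)]_{\leq k}\bigr)
$$
are quasi-isomorphisms.
\end{lemma}

\begin{proof}
Call a functor $F$ with values in abelian groups \emph{acyclic} if $0\to F(\emptyset)\to\check C(F)$ is exact. Extensions of acyclic functors are acyclic. Fix a simplicial degree $n$ and put $L(J)=\DK(A(J))_n$. Since the \v Cech complex has finite length, it suffices to show that $\operatorname{Sym}^iL$ is acyclic for $i\leq k$.

Let $\Omega$ be the disjoint union of $V$ and $n$ copies of $E$. Let $\Omega(J)\subset\Omega$ be the union of $J$ and the $n$ copies of $E(J)$. We have a natural exact sequence
$$
0\longrightarrow\Lambda\longrightarrow L(J)\longrightarrow\Lambda^{\Omega\setminus\Omega(J)}\longrightarrow0 .
$$
So $\operatorname{Sym}^iL(J)$ has a natural filtration with graded pieces $\operatorname{Sym}^{i-l}\Lambda\otimes\operatorname{Sym}^l(\Lambda^{\Omega\setminus\Omega(J)})$. Each of these is a direct sum of functors $F_\mu$, indexed by the multisets $\mu$ of $l\leq k$ elements of $\Omega$. Here $F_\mu(J)$ is a fixed group if $\mu$ is disjoint from $\Omega(J)$, and is zero otherwise.

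At most $2k$ vertices belong to $\mu$ or are ends of edges in $\mu$. Choose a vertex $v$ of $K$ that is not among them. Then $F_\mu(J)\to F_\mu(J\cup\{v\})$ is an isomorphism for all $J$. Hence the complex $F_\mu(\emptyset)\to\check C(F_\mu)$ is a shifted cone of an isomorphism, and $F_\mu$ is acyclic.
\end{proof}

Lemma \ref{lem:Cech} and the projection $A\oplus\Lambda\to\Lambda$ give homomorphisms
\begin{align*}
\beta&\colon\check H(\Z[BU])\longrightarrow\check H\bigl(\Z[\DK A(-)]_{\leq k}\bigr)\cong H_0\bigl(\Z[\DK(A\oplus\Lambda)]_{\leq k}\bigr)\longrightarrow\Z[\Lambda]_{\leq k},\\
\bar\beta&\colon\check H(U[1])\longrightarrow\check H(A(-))\cong H_0(A\oplus\Lambda)\longrightarrow\Lambda .
\end{align*}
By the naturality of $\epsilon$, they satisfy $\epsilon\circ\beta=\bar\beta\circ\epsilon$.

For vertices $v\neq w$ of $K$ and $\lambda\in\Lambda$, let $\lambda[vw]$ be the chain supported on the edge of $K$ between them whose boundary is $(\tau_w^{-1}\lambda)w-(\tau_v^{-1}\lambda)v$. Put $\lambda[vv]=0$. Since $U$ is full, it contains the cycles
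$$
\lambda[uvw]\coloneqq\lambda[uv]+\lambda[vw]-\lambda[uw].
$$

\begin{lemma}\label{lem:alpha}
Let $o$ be a vertex of $K$. The elements $z_{vw}=\lambda[ovw]\in U(\{v,w\})$ form a \v Cech $1$-cocycle. Its class $\alpha(\lambda)\in\check H(U[1])$ is independent of $o$, and $\bar\beta(\alpha(\lambda))=\lambda$.
\end{lemma}

\begin{proof}
We have $(\delta z)_{uvw}=\lambda[uvw]$. This is supported on $E(\{u,v,w\})$, so it vanishes in $U(\{u,v,w\})$. The cocycles for $o$ and $o'$ differ by the coboundary of $v\mapsto\lambda[oo'v]$.

Put $x_v=\lambda[ov]\in A(\{v\})_1$. Since $\lambda[vw]$ vanishes in $A(\{v,w\})$, we have $\delta x=-z$. On the other hand, $\partial x_v$ is the image in $A(\{v\})_0$ of the element $(-(\tau_o^{-1}\lambda)o,\lambda)\in A(\emptyset)_0$. So $z$ is homologous in $\check C(A(-))$ to the image of that element, whose second coordinate is $\lambda$.
\end{proof}

Let $\alpha'\colon\Lambda'\to\check H(U'[1])$ be the corresponding map for $\Lambda'$, and define
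$$
\sigma_{K,\tau}\coloneqq\beta\circ\Phi_\ast\circ\alpha'\colon\Lambda'\longrightarrow\Z[\Lambda]_{\leq k}.
$$

\begin{lemma}\label{lem:sigma}
These maps have the following properties:
\begin{enumerate}
\item\label{item:sigma:1} $\epsilon\circ\sigma_{K,\tau}=\varphi$;
\item\label{item:sigma:2} $\sigma_{K',\tau|_{K'}}=\sigma_{K,\tau}$ for every complete subgraph $K'\subset K$ with at least $2k+1$ vertices;
\item\label{item:sigma:3} $\sigma_{K,\gamma\tau}=\gamma\circ\sigma_{K,\tau}\circ\gamma^{-1}$ for all $\gamma\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \eqref{item:sigma:1}, we compute
$\epsilon\beta\Phi_\ast\alpha'=\bar\beta\epsilon\Phi_\ast\alpha'=\bar\beta\varphi\alpha'=\bar\beta\alpha\varphi=\varphi$.

For \eqref{item:sigma:2}, restrict \v Cech cochains from $K$ to $K'$. Restriction commutes with $\Phi_\ast$. It preserves $\alpha'$, because we may take $o$ in $K'$. It commutes with $\beta$, because the complexes $A(J)$ for $J$ in $K'$, including $A(\emptyset)$, are the same for both cliques.

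For \eqref{item:sigma:3}, note that $\Phi_\ast$ does not depend on $\tau$. The automorphism $\id_A\oplus\gamma$ of $A\oplus\Lambda$ carries the complexes $A(J)$ for $\tau$ to those for $\gamma\tau$. So passing from $\tau$ to $\gamma\tau$ replaces $\beta$ by $\gamma\circ\beta$. By the definition of $\lambda[vw]$, it replaces $\alpha'$ by $\alpha'\circ\gamma^{-1}$.
\end{proof}

Let $K_1$ and $K_2$ be the complete graphs on $V_1$ and $V_2$. For $\gamma\in G$, let $K^\gamma$ be their union with all edges from $V_1$ to $V_2$ that have label $\gamma$. We frame $K^\gamma$ by $\tau=\gamma$ on $V_1$ and $\tau=1$ on $V_2$. By Lemma \ref{lem:sigma},
$$
\sigma_{K_2,1}=\sigma_{K^\gamma,\tau}=\sigma_{K_1,\gamma}=\gamma\circ\sigma_{K_1,1}\circ\gamma^{-1}.
$$
The left hand side does not depend on $\gamma$. So $\sigma=\sigma_{K_1,1}$ is equivariant, and Theorem \ref{thm:equivariant} follows. \qed

\subsection{Passage to permutation lattices}

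\begin{proposition}\label{prop:permutation}
Let $\varphi\colon\Lambda'\to\Lambda$ be a map of $G$-lattices with $\rk\Lambda\leq r$, and let $k=r|G|^4$. Assume that there is an equivariant homomorphism $\sigma\colon\Lambda'\to\Z[\Lambda]_{\leq k}$ with $\epsilon\circ\sigma=\varphi$. Then $\varphi$ factors through a permutation lattice.
\end{proposition}

\begin{proof}
The maps that factor through a permutation lattice form a subgroup $T\subset\Hom_G(\Lambda',\Lambda)$. It contains $|G|\cdot\Hom_G(\Lambda',\Lambda)$, because multiplication by $|G|$ on $\Lambda$ factors through the free module $\Z[G]\otimes\Lambda$. Let $p$ be a prime dividing $|G|$, and write $|G|=ab$, where $a$ is a power of $p$ and $p\nmid b$. It suffices to show that $b^3\varphi\in T$.

Put $q=a^2$ and $\Pi=\Z[\Lambda/q\Lambda]$, which is a permutation lattice. The ring $\Pi/p$ is a quotient of $\F_p[x_1,\dots,x_r]/(x_1^q,\dots,x_r^q)$, so $\mathfrak a^{rq}$ maps to $p\Pi$. Hence $\mathfrak a^{rq^2}$ maps to $q\Pi$. Since $rq^2\leq k$, the map $\sigma$ induces an equivariant map $u\colon\Lambda'\to\Pi/q$. Let $w\colon\Pi\to\Lambda/q$ be the map $[x]\mapsto x$. Then $w\circ u\equiv\varphi$ modulo $q$.

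Let $L$ be any $G$-lattice and let $x\in(L/q)^G$ have coboundary $\xi\in H^1(G,L)$. The reduction of $bx$ modulo $a$ has coboundary $ab\,\xi=0$, so it lifts to $L^G$. Applying this to $u$ and $w$, we find equivariant maps $\wt u\colon\Lambda'\to\Pi$ and $\wt w\colon\Pi\to\Lambda$ with $\wt w\circ\wt u\equiv b^2\varphi$ modulo $a$. Thus $b^2\varphi\in T+a\cdot\Hom_G(\Lambda',\Lambda)$, and so $b^3\varphi\in T$.
\end{proof}

\section{Construction of degenerations of $G$-covers}

Throughout this section, $\wt C\to C$ is a $G$-cover and $h$ is the genus of $C$.

\subsection{Curves with trivial monodromy}
A \emph{good system} is a collection of disjoint simple closed curves $c_1,\dots,c_M\subset C^\circ$, each with trivial monodromy, such that the preimage of $C^\circ\setminus\bigcup c_i$ in $\wt C$ is connected. The pigeonhole argument in the next proof is that of Dunfield and Thurston \cite{DT}.

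\begin{lemma}\label{lem:good}
If $h\geq M+2|G|$, then there is a good system of $M$ curves.
\end{lemma}

\begin{proof}
Consider a connected subsurface of $C^\circ$ of genus at least $|G|$. Cut it along $|G|$ disjoint curves with connected complement, and choose a disc with $|G|$ holes whose holes consist of one copy of each curve. Let $x_1,\dots,x_{|G|}$ be standard loops around the holes. Two of the $|G|+1$ loops $1,x_1,x_1x_2,\dots$ have the same monodromy. So some product $x_ix_{i+1}\cdots x_l$ has trivial monodromy, and it is represented by a non-separating simple closed curve.

Repeating this, we find $M+|G|$ disjoint curves with trivial monodromy and connected complement. The preimage of that complement has at most $|G|$ components. As long as it is disconnected, some lift of one of the curves joins two different components, because $\wt C$ is connected. Discarding that curve lowers the number of components. After fewer than $|G|$ such steps we have a good system, and any $M$ of its curves form a good system as well.
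\end{proof}

Given a good system, cut $C^\circ$ along it and glue a disc, called a \emph{cap}, to each new boundary circle. We obtain a surface $F$ with a connected unramified $G$-cover $\wt F$. A lift of $c_i$ to $\wt C$ determines lifts of both of its caps.

\begin{lemma}\label{lem:discs}
Partition the caps into classes, and choose a lift of each cap to $\wt F$. Then there are disjoint discs in $F$, one for each class, such that the chosen lifts of the caps in a class all lie in the interior of a single lift of its disc.
\end{lemma}

\begin{proof}
Start with arbitrary disjoint discs away from the caps, and choose a lift of each. Since $\wt F$ is connected, we can shrink a cap and drag it along a path that avoids the other caps, until its chosen lift lies in the desired lifted disc. Do this for one cap after the other, by ambient isotopies of $F$. The preimages of the initial discs under the resulting diffeomorphism have the required property.
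\end{proof}

Let $c\subset C^\circ$ be an oriented closed curve with trivial monodromy. A lift $\wt c$ trivializes $\Lambda$ along $c$. Poincar\'e duality and restriction then give maps
$$
i_{\wt c}\colon\Lambda\longrightarrow H^1_c(C^\circ,\Lambda)\longrightarrow H(\Lambda)\qquad\text{and}\qquad r_{\wt c}\colon H(\Lambda)\longrightarrow H^1(c,\Lambda)=\Lambda ,
$$
with $r_{\gamma\wt c}=\gamma\circ r_{\wt c}$. If two such curves $b$ and $c$ cross exactly once and their lifts meet, then $r_{\wt c}\circ i_{\wt b}=\pm\id$. If $c$ is simple, then the Dehn twist about $c$ acts on $H(\Lambda)$ as $1+N_c$, where
\begin{equation}\label{eq:PL}
N_c=\pm\,i_{\wt c}\circ r_{\wt c}.
\end{equation}

\subsection{Existence of the degeneration}

\begin{proposition}\label{prop:degeneration}
Let $\Gamma$ be the graph from Section \ref{subsec:graph}, and assume that
$$
h\geq(|G|+1)(2k+1)^2+2|G|.
$$
Then there is a smooth affine variety $B$ with local coordinates $(t_s)_{s\in S}$, where $S\supset E$, and a family of $G$-covers over $B^\star$, with the following properties:
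\begin{enumerate}
\item $B^\star$ dominates the component of the Hurwitz space that contains $\wt C\to C$;
\item for every $G$-lattice $\Lambda$, the abelian scheme $P(\Lambda)\to B^\star$ has unipotent monodromy near $0$, and its sheaf \eqref{eq:U} is the sheaf of a full subgroup of $\Lambda^E$, functorially in $\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
At most $(|G|+1)(2k+1)^2$ edges of $\Gamma$ avoid $\ast$. By Lemma \ref{lem:good}, there is a good system $(c_e)$ indexed by these edges. Choose lifts $\wt c_e$. For $e\colon v\to w$, assign one cap of $c_e$ to $v$, with the lift given by $\wt c_e$. Assign the other cap to $w$, with the lift given by $\gamma_e\wt c_e$. Lemma \ref{lem:discs} provides a disc for each $v\in V$. If $e$ is the edge from $v$ to $\ast$, let $c_e$ be the boundary of that disc.

The curves $c_e$, $e\in E$, cut $C^\circ$ into planar pieces $F_v$, $v\in V$, and one more piece $F_\ast$, which has connected preimage in $\wt C$. The dual graph is $\Gamma$. The lifted discs trivialize the local system $\Lambda$ on each $F_v$, and parallel transport across $c_e$ from $F_v$ to $F_w$ is multiplication by $\gamma_e$.

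Pinch all the curves $c_e$. This gives a stable curve, marked by the branch points, with a $G$-cover that is \'etale over the nodes. The cover extends over an \'etale neighborhood $B$ of the corresponding point $0$ in the stack of stable pointed curves, see \cite{ACV}. Let $t_e$ be the smoothing parameter of the node $e$. Complete these functions to local coordinates $(t_s)_{s\in S}$, and shrink $B$ so that it is affine and the curves over $B^\star$ are smooth. This proves the first property.

Orient each $c_e$ according to $e$, and trivialize $\Lambda$ on it by means of the source of $e$. Restriction to these curves gives a map $(r_e)\colon H(\Lambda)\to\Lambda^E$. Let $U$ be its image. We have $N_s=0$ for $s\notin E$, and $N_e$ is given by \eqref{eq:PL}. Every edge $e$ lies on a triangle through $\ast$, and the preimage of $F_\ast$ is connected. So some closed curve with trivial monodromy crosses $c_e$ exactly once. The map $i$ in \eqref{eq:PL} is therefore injective, and $\ker N_e=\ker r_e$. Hence the group \eqref{eq:U} is the image of $U$ in $\Lambda^{I\cap E}$.

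The periods of a class along the boundary of $F_v$ add up to zero, so $U\subset\ker\partial$. An element of $\ker\partial$ supported on a triangle in $V$ defines a flat section of $\Lambda$ along a loop that crosses just the three corresponding curves. Up to sign, the Poincar\'e dual class in $H^1_c(C^\circ,\Lambda)$ maps to the given element. So $U$ is full.
\end{proof}

\subsection{Homomorphisms between generalized Prym varieties}

\begin{proposition}\label{prop:full}
Assume that $h\geq2|G|+2$ and that $\wt C\to C$ is very general. Then for all $G$-lattices $\Lambda'$ and $\Lambda$, the map $\Hom_G(\Lambda',\Lambda)\to\Hom(P(\Lambda'),P(\Lambda))$ is bijective.
\end{proposition}

\begin{proof}
Let $c_1,c_2$ be a good system with lifts $\wt c_1,\wt c_2$, and let $\gamma\in G$. Apply Lemma \ref{lem:discs} to the lifts $\wt c_1$ and $\gamma\wt c_2$ and to two classes, each consisting of one cap of $c_1$ and one cap of $c_2$. Joining the caps by arcs inside the discs, we get a simple closed curve $b$ that crosses each $c_l$ once and has a closed lift $\wt b$ meeting $\wt c_1$ and $\gamma\wt c_2$. For each of these three curves, $i$ is therefore injective and $r$ is surjective. In particular, $P(\varphi)$ determines $\varphi$.

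Let $\psi\colon H(\Lambda')\to H(\Lambda)$ be a morphism of Hodge structures. Since the cover is very general, $\psi$ commutes with a subgroup of finite index in the monodromy group. So it commutes with all operators \eqref{eq:PL}, and it preserves their kernels and images. Thus there are additive maps $\varphi_1,\varphi_2,\chi\colon\Lambda'\to\Lambda$ with
$$
r_{\wt c_l}\circ\psi=\varphi_l\circ r_{\wt c_l}\qquad\text{and}\qquad\psi\circ i_{\wt b}=i_{\wt b}\circ\chi .
$$
Applying $r_{\wt c_1}$ and $r_{\gamma\wt c_2}$ to the last equation gives $\varphi_1=\chi=\gamma\varphi_2\gamma^{-1}$. This holds for all $\gamma$, so $\varphi_1$ is equivariant. After subtracting $P(\varphi_1)$, we may assume that $r_{\wt c_1}\circ\psi=0$, and we have to show that $\psi=0$.

We have $\psi N_{c_1}=N_{c_1}\psi=0$, so $\psi\circ i_{\wt c_1}=0$. The argument above also gives $\psi\circ i_{\wt b}=0$ for every simple closed curve $b$ with trivial monodromy that crosses $c_1$ once. Since $H(\Lambda')_\Q=(H_1(\wt C,\Q)\otimes\Lambda')_G$, it remains to see that the lifts of $c_1$ and of all such $b$ span $H_1(\wt C,\Q)$.

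Form $F$ and $\wt F$ for the good system consisting of $c_1$ alone. Modulo the lifts of $c_1$, the space $H_1(\wt C,\Q)$ is spanned by $H_1(\wt F,\Q)$ and by the lifts of a single $b$. Regard $b$ as an arc in $F$ between the two caps. Let $\ell$ be a loop with trivial monodromy that is based at the terminal cap and avoids the other one. Dragging the terminal cap along $\ell$ turns $b$ into an embedded arc $b'$ that is homotopic in $F$ to $b\cdot\ell$. It closes up to another curve of the required kind, with $\wt b'\equiv\wt b+\wt\ell$ modulo the lifts of $c_1$. The classes $\wt\ell$ span $H_1(\wt F,\Q)$ because $\wt F$ is connected.
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part \eqref{item:main:1} is Proposition \ref{prop:full}. If $\varphi$ factors through a permutation lattice $\Pi$, then $P(\varphi)$ factors through $P(\Pi)$, which is a product of Jacobians.

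Conversely, assume that $P(\varphi)$ factors through a product of Jacobians, and put $k=r|G|^4$. We have
$$
(|G|+1)(2k+1)^2+2|G|\leq20r^2|G|^9\leq h,
$$
so Proposition \ref{prop:degeneration} applies. There are only countably many maps of $G$-lattices up to isomorphism, so we may regard our cover as a very general fiber of the family over $B^\star$. By Theorem \ref{thm:lift}, the map $\varphi\colon U'[1]\to U[1]$ lifts to $\Z[BU]$. By Theorem \ref{thm:equivariant}, $\varphi$ has an equivariant lifting to $\Z[\Lambda]_{\leq k}$. By Proposition \ref{prop:permutation}, it factors through a permutation lattice.
\end{proof}

For the corollaries, we recall the dictionary between curve classes and homomorphisms. The Hodge classes in $H_2(X,\Z)\subset H_1(X,\Z)^{\otimes2}$ correspond to the self-dual homomorphisms $\widehat X\to X$. The class of a smooth curve $u\colon Z\to X$ corresponds to $u_\ast\circ u^\ast\colon\widehat X\to JZ\to X$. The minimal class of a principal polarization corresponds to the inverse of that polarization.

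Similarly, the Hodge classes in the K\"unneth summand $H_1(\widehat{X'},\Z)\otimes H_1(X,\Z)$ of $H_2(\widehat{X'}\times X,\Z)$ correspond to the homomorphisms $X'\to X$. For a curve $(u',u)\colon Z\to\widehat{X'}\times X$, the component in this summand is the class of
$$
(u',u)_\ast Z-(u',0)_\ast Z-(0,u)_\ast Z,
$$
and it corresponds to $u_\ast\circ u'^\ast$. So a class in this summand is algebraic if and only if the homomorphism factors through a product of Jacobians. Theorem \ref{thm:main} thus determines both the Hodge classes and the algebraic classes in this summand when $X'=P(\Lambda')$ and $X=P(\Lambda)$.

\begin{proof}[Proof of Corollary \ref{cor:IHC}]
Apply Theorem \ref{thm:main} to $\varphi=m\cdot\id_\Lambda$. The second assertion then follows from the equivalence \cite[Theorem 1.4]{Voisin} recalled in the introduction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Abel-Prym}]
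Since the cover is \'etale, Poincar\'e duality identifies the dual of $P(\Lambda)$ with $P(\Lambda^\vee)$, compatibly with transposition of maps. By Theorem \ref{thm:main}\eqref{item:main:1}, the Hodge classes in $H_2(P(\Lambda),\Z)$ correspond to the symmetric tensors in $(\Lambda\otimes\Lambda)^G=\Hom_G(\Lambda^\vee,\Lambda)$. The Abel--Prym curve of $\lambda$ corresponds to the composition $\Lambda^\vee\to\Z[G/G_\lambda]\to\Lambda$, that is, to $\sum_{\mu\in G\lambda}\mu\otimes\mu$.

Let $\varphi$ be the tensor of $Z$. By Theorem \ref{thm:main}\eqref{item:main:2}, it factors through $\Z[\Omega]$ for a finite $G$-set $\Omega$. So $\varphi=\sum_{x\in\Omega}\lambda_x\otimes\mu_x$ for equivariant maps $x\mapsto\lambda_x$ and $x\mapsto\mu_x$. As $\varphi$ is symmetric,
$$
2\varphi=\sum_{x\in\Omega}(\lambda_x+\mu_x)^{\otimes2}-\sum_{x\in\Omega}\lambda_x^{\otimes2}-\sum_{x\in\Omega}\mu_x^{\otimes2}.
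$$
Each of the three sums is an integral combination of tensors of Abel--Prym curves.
\end{proof}

A permutation lattice has vanishing $H^1$ for every subgroup $G'\subset G$. Therefore
\begin{equation}\label{eq:H1}
m(\Lambda)\cdot H^1(G',\Lambda)=0\qquad\text{for all }G'\subset G .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:degree-d}]
Let $\wt C\to C$ be the Galois closure, with group $G$, and write $C'=\wt C/G'$. Let $\Lambda$ be the kernel of the augmentation $\Z[G/G']\to\Z$. By assumption, every fiber of $\nu\colon C'\to C$ contains an unramified point. So the sequence $0\to j_\ast\Lambda\to\nu_\ast\Z\to\Z\to0$ is exact, and its long exact sequence shows that $X=P(\Lambda)$. We have $H^1(G,\Lambda)=\Z/d$, so $d\mid m(\Lambda)$ by \eqref{eq:H1}. The map $\Z[G/G']\to\Lambda$ that sends a basis element $x$ to $dx-\sum_{y\in G/G'}y$ restricts to multiplication by $d$ on $\Lambda$. Hence $m(\Lambda)=d$, and Corollary \ref{cor:IHC} applies.
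\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:E8}]
Let $\Lambda=E_8$. The principal polarization of $X$ is induced by the unimodular form on $\Lambda$, so $\theta_{g-1}$ corresponds to the inverse form. The sum of $x\otimes x$ over the $240$ roots is $W(E_8)$-invariant and has trace $480$, so it is $60$ times the inverse form. Thus the Abel--Prym curve of a root has class $60\cdot\theta_{g-1}$.

If $m\cdot\theta_{g-1}$ is algebraic, then $m(\Lambda)=m(X)$ divides $m$. It remains to show that each $l\in\{3,4,5\}$ divides $m(\Lambda)$. Choose a simple root whose coefficient in the highest root is $l$, and let $\varpi$ be the dual fundamental weight. Let $G'$ be generated by the reflections in the highest root and in the other seven simple roots. These eight roots are linearly independent, so $\Lambda^{G'}=0$ and $H^1(G',\Lambda)=(\Lambda_\Q/\Lambda)^{G'}$. Each of them has integral product with $\varpi/l$. So $\varpi/l$ defines an element of order $l$ in this group, and \eqref{eq:H1} gives $l\mid m(\Lambda)$.
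\end{proof}

\begin{remark}\label{rem:Ag}
Let $X$ be as in Corollary \ref{cor:degree-d}. By Zarhin's trick, $(X\times\widehat X)^4$ has a principal polarization, and so do its products with elliptic curves. By specialization, $d$ divides the least algebraic multiple of $\theta_{g-1}$ on a very general principally polarized abelian variety of any dimension $g\geq8\dim X$. This holds for all $d$, including prime powers. For prime $d$, the range $g\geq2d$ obtained in \cite{ES} is much better.
\end{remark}

\end{document}
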